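\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{\overline\phi}
\newcommand{\lo}{\underline\phi}
\DeclareMathOperator*{\osc}{osc}

\title[Sharp boundary behavior with measurable coefficients]{Sharp boundary behavior of kinetic equations with measurable coefficients and of fully nonlinear kinetic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the sharp behavior at an absorbing wall of solutions to kinetic Fokker-Planck equations in nondivergence form with bounded measurable coefficients. In every dimension and every $C^2$ domain, positive solutions lie between two explicit profiles. The optimal exponent at the grazing set is $\frac3\pi\arctan\frac{\sqrt3}{1+2K^{1/3}}$, where $K$ is the ellipticity ratio. For fully nonlinear kinetic equations, we prove an analogue of Krylov's boundary theorem and the optimal H\"older regularity up to the boundary. The same barriers give the optimal regularity in Fichera's problem where inflow and outflow meet nondegenerately.
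\end{abstract}

\maketitle

\section{Introduction}

\subsection{The equation}

Let $\Omega\subset\R^d$ be a domain with $C^2$ boundary, and let $\xi(x)$ be the signed distance to $\partial\Omega$, positive inside. Near $\partial\Omega$, set
\[
e=\nabla\xi,\qquad w=v\cdot e(x),\qquad r=(\xi^2+w^6)^{1/6}.
\]
The boundary of $\cD=\R\times\overline\Omega\times\R^d$ consists of the incoming part $\gamma_-=\{\xi=0,\,w>0\}$, the outgoing part $\gamma_+=\{\xi=0,\,w<0\}$, and the grazing set $\gamma_0=\{r=0\}$. With $Y=\partial_t+v\cdot\nabla_x$, our subject is
\begin{equation}\label{e.kfp}
Yf=a:D_v^2f+\mathbf b\cdot\nabla_vf+k\quad\text{where }\xi>0,\qquad f=0\quad\text{on }\gamma_-.
\end{equation}
The coefficients are measurable functions of $(t,x,v)$, the matrix $a$ is symmetric, and
\begin{equation}\label{e.bounds}
0<\lambda\,\mathrm{Id}\le a\le\Lambda\,\mathrm{Id},\qquad|\mathbf b|\le b,\qquad|k|\le h.
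\end{equation}

\subsection{Informal discussion of the main results}

For the constant coefficient equation in a half-space, Henderson, Lucertini, and Wang \cite{HLW} showed that solutions are controlled near $\gamma_0$ by one steady solution. That solution vanishes like $r^{1/2}$ at $\gamma_0$ and exponentially at $\gamma_-$. Discussing equations in divergence form, they predicted that rough coefficients replace $1/2$ by some exponent depending on the ellipticity.

We find this exponent for \eqref{e.kfp}. For $K>0$, let
\begin{equation}\label{e.alpha}
\alpha(K)=\frac3\pi\arctan\frac{\sqrt3}{1+2K^{1/3}},
\qquad\text{that is,}\qquad
\sin\frac{\pi(1-\alpha)}3=K^{1/3}\sin\frac{\pi\alpha}3 .
\end{equation}
The function $\alpha$ decreases from $1$ to $0$, and $\alpha(K)+\alpha(1/K)=1$. For $A,B>0$ there is an explicit profile $\phi_{A,B}(\xi,w)$, given in \eqref{e.formula}, such that, with $\alpha=\alpha(A/B)$,
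\begin{equation}\label{e.asymp}
\phi_{A,B}(\xi,w)\approx
\begin{cases}
r^{\alpha}&\text{if }w^3\le\xi,\\[2pt]
\xi^{\alpha/3}\,(\xi/w^3)^{(\alpha+2)/3}\,e^{-w^3/(9A\xi)}&\text{if }w^3\ge\xi.
\end{cases}
\end{equation}
When $k=0$, every positive solution of \eqref{e.kfp} satisfies
\[
c\,\phi_{\lambda,\Lambda}\le f\le C\,\phi_{\Lambda,\lambda}
\]
near each grazing point, and both bounds are attained. The two exponents add up to one and do not depend on the dimension or the domain.

For a fully nonlinear equation $Yf=F(z,D^2_vf)$, we obtain an asymptotic expansion at each grazing point. Its exponents are determined by just two numbers, $F(z,\pm e\otimes e)$, and in general they vary along the wall.

\subsection{Precise statements of main results: measurable coefficients}

Fix a bounded open set $U\subset\R^{1+2d}$ that meets $\gamma_0$ and near whose closure $\xi$ is $C^2$. Throughout, $f$ is bounded and continuous on $U\cap\cD$, and $\|f\|=\sup|f|$. Let $\cM^\pm$ be the Pucci operators with constants $\lambda,\Lambda$, and put
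\[
L^\pm f=Yf-\cM^\pm(D_v^2f)\mp b|\nabla_vf|.
\]
Differential inequalities are understood in the viscosity sense in $U\cap\{\xi>0\}$. Classical solutions of \eqref{e.kfp}, and their locally uniform limits, satisfy $L^+f\le h$ and $L^-f\ge-h$. We write
\[
\alpha_*=\alpha(\Lambda/\lambda)\in(0,\tfrac12],\qquad \up=\phi_{\Lambda,\lambda},\qquad \lo=\phi_{\lambda,\Lambda}.
\]

\begin{Theorem}\label{t.main}
Let $z_0\in U\cap\gamma_0$. There are a neighborhood $V$ of $z_0$ in $\cD$ and a constant $C$, depending only on $d,\lambda,\Lambda,b,\Omega,U,z_0$, with the following properties.
\begin{enumerate}
\item[(i)] If $L^+f\le h$ and $f\le0$ on $\gamma_-$, then $f\le C(\|f\|+h)\,r^{\alpha_*}$ in $V$. If also $h=0$, then $f\le C\|f\|\,\up(\xi,w)$ in $V$.
\item[(ii)] If $L^-f\ge0$ and $f>0$ where $\xi>0$, then $f\ge c\,\lo(\xi,w)$ in $V$ for some $c>0$.
\end{enumerate}
Both parts are sharp: in $\Omega=\{x_1>0\}$, each of $\up(x_1,v_1)$ and $\lo(x_1,v_1)$ is a classical solution of an equation \eqref{e.kfp}--\eqref{e.bounds} with $\mathbf b=0$ and $k=0$.
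\end{Theorem}

For large $K=\Lambda/\lambda$, we have $\alpha_*\sim\frac{3\sqrt3}{2\pi}K^{-1/3}$. Since $\lo$ has degree $1-\alpha_*<1$, a positive solution with $k\ge0$ is never Lipschitz in $v$ at a grazing point, whatever the coefficients are.

\subsubsection{Previous results}

The profile $\phi_{1,1}$ comes from the study of integrated Brownian motion; see \cite{GJW}. Hwang, Jang, and Vel\'azquez \cite{HJV} and Hwang, Jang, and Jung \cite{HJJ} used barriers to reach every exponent below $1/2$ for constant coefficients. The endpoint in a half-space is due to \cite{HLW}. Zhu \cite{Zhu2} proved a priori $C^{1/2}$ estimates. Kim and Weidner \cite{KW1} proved $C^{1/2}$ regularity for divergence form equations with H\"older coefficients in $C^{2,\eps}$ domains, and higher order expansions for smoother data. See also their work on boundary Harnack estimates \cite{KW2} and on Maxwell boundary conditions \cite{KW3}. These sharp results concern linear equations with regular coefficients.

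For measurable coefficients in divergence form, Silvestre \cite{Sil} and Zhu \cite{Zhu1} obtained H\"older continuity up to the boundary with an unspecified exponent. In nondivergence form, the interior Krylov-Safonov theory is very recent \cite{HZ,LMMNSZ}. We use those two preprints for Theorems \ref{t.expansion} and \ref{t.holder} only; Theorem \ref{t.cited} states what we take from them.

The exponent \eqref{e.alpha} is, up to normalization, a persistence exponent of Isozaki and Kotani \cite{IK}, who studied integrals of Brownian motion with different weights on the two half-lines. We do not claim that one-dimensional linear computation as new. Our point is that this model is extremal among all equations \eqref{e.kfp} and governs the fully nonlinear ones. Pairs of exponents depending on ellipticity also arise for elliptic equations in cones \cite{ASS} and for nonlocal equations \cite{RS}, and these works guided ours.

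\subsubsection{Generalizations}

Theorem \ref{t.main} applies to classical solutions of $Yf=\nabla_v\cdot(a\nabla_vf)$, with constants that involve a bound on $\nabla_v\cdot a$ but no regularity in $(t,x)$. It does not extend to divergence form with $a$ rough in $v$. In Section \ref{s.profile} we exhibit a solution of such an equation with the smaller exponent $\alpha(\Lambda^2/\lambda^2)$. This confirms the prediction of \cite{HLW}, but we do not determine the sharp exponent for that class.

Theorem \ref{t.main} concerns decay at the wall; we do not determine the optimal interior exponent for measurable coefficients. Our estimates are local, and we do not track their dependence on large velocities.

\subsection{Precise statements of main results: fully nonlinear equations and Fichera's problem}

Let $F(z,M)$ satisfy, for all symmetric matrices $M,N$ and all $s\ge0$,
\begin{equation}\label{e.F}
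\cM^-(M-N)\le F(z,M)-F(z,N)\le\cM^+(M-N),\qquad F(z,sM)=sF(z,M).
\end{equation}
No convexity is assumed. Fix $\sigma\in(0,1]$. With the kinetic cylinders $Q_\rho(z)$ of Section \ref{s.kinetic}, consider
\begin{equation}\label{e.fnl}
|Yf-F(z,D_v^2f)|\le b|\nabla_vf|+h,\qquad
\osc_{Q_\rho(z)\cap\gamma_-\cap U}f\le h\rho^{1/2+\sigma}\quad\text{for all }z,\rho .
\end{equation}
This covers Bellman and Isaacs equations with bounded lower order terms and H\"older inflow data. Define
\[
A(z)=F(z,e\otimes e),\qquad B(z)=-F(z,-e\otimes e),\qquad \alpha_+=\alpha(A/B),\qquad\alpha_-=1-\alpha_+ .
\]
Note that $A,B\in[\lambda,\Lambda]$. Given $z_0\in\gamma_0$, freeze these quantities at $z_0$ and set
\[
\phi_+=\phi_{A,B},\qquad\phi_-=\phi_{B,A},\qquad \Phi_m=m^+\phi_+-m^-\phi_-\quad(m\in\R).
\]

\begin{Theorem}\label{t.expansion}
Assume \eqref{e.F} and \eqref{e.fnl}. Let $z_0\in U\cap\gamma_0$, and suppose that
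\[
|A(z)-A(z_0)|+|B(z)-B(z_0)|\le H|z-z_0|^\sigma .
\]
There are $C,\eps,\rho_0>0$, depending only on the data listed in Section \ref{s.notation}, such that the following hold.
\begin{enumerate}
\item[(a)] Let $\beta=\min\{\alpha_+,\alpha_-\}$. There is $m$ with $|m|\le C(\|f\|+h)$ such that, for $\rho\le\rho_0$,
\begin{equation}\label{e.expansion}
|f-f(z_0)-\Phi_m(\xi,w)|\le C(\|f\|+h)\,\rho^{\beta+\eps}\qquad\text{in }Q_\rho(z_0)\cap\cD .
\end{equation}
\item[(b)] If $h=0$, $f=0$ on $\gamma_-$, and $f>0$ where $\xi>0$, then the same holds with $\beta=\alpha_+$ and with $m>0$.
\end{enumerate}
\end{Theorem}

This is a kinetic form of Krylov's boundary theorem \cite{Kry}. For a linear equation, $A=B=e\cdot ae$. Hence the exponent $1/2$ and the expansion survive if this single entry is H\"older continuous at $z_0$, however rough the other entries are.

\begin{Theorem}\label{t.holder}
Assume \eqref{e.F}, \eqref{e.fnl}, and $|F(z,M)-F(z',M)|\le H|z-z'|^\sigma\|M\|$. Let
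\[
\beta=\inf_{U\cap\gamma_0}\min\{\alpha_+,\alpha_-\}.
\]
Then $f\in C^\beta_{\rm kin}$ up to the boundary. That is, for $z$ in a compact subset of $U\cap\cD$ and small $\rho$,
\[
\osc_{Q_\rho(z)\cap\cD}f\le C(\|f\|+h)\,\rho^\beta .
\]
\end{Theorem}

The exponent is optimal for every $F=F(M)$, since $\Phi_{\pm1}(x_1,v_1)$ solve $Yf=F(D_v^2f)$ in the half-space. In any domain, Theorem \ref{t.expansion}(b), applied to $\pm f$, shows that positive and negative solutions of the homogeneous problem vanish exactly to the orders $\alpha_+$ and $\alpha_-$.

Our last result needs no kinetic structure. Let $D$ be a smooth domain in a closed manifold, with smooth defining function $\xi$, positive in $D$. Let $X_0,\dots,X_n$ be smooth vector fields, with $X_1,\dots,X_n$ tangent to $\partial D$, and put $w=X_0\xi$. Fichera's problem is
\[
\cA u+\mu u=k\ \text{ in }D,\qquad u=0\ \text{ on }\Sigma=\{\xi=0,\,w\ge0\},\qquad\text{where }\cA=X_0-\sum_{i\ge1}X_i^2 .
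\]
By its solution we mean $u(y)=\E\int_0^\tau e^{-\mu t}k(y_t)\,dt$, where $y_t$ is the diffusion with generator $-\cA$ started at $y$, and $\tau$ is its exit time from $D$. The classical smoothness theorems \cite{KN,OR} take $\mu$ large and keep the part of the boundary that carries data apart from the rest. We allow the two parts to meet.

\begin{Theorem}\label{t.fichera}
Suppose that $\sum_{i\ge1}(X_iw)^2>0$ on the junction $\{\xi=w=0\}$. If $\mu$ is large and $k\in C^{1/6}(\overline D)$, then $u\in C^{1/6}(\overline D)$. If $k>0$ on $\overline D$ and the junction is nonempty, then $u\notin C^s(\overline D)$ for any $s>1/6$.
\end{Theorem}

\subsection{Organization of the paper}

Section \ref{s.strategy} describes the method, and Section \ref{s.kinetic} collects the basic tools. In Section \ref{s.main} we state three intermediate results and deduce Theorems \ref{t.main} and \ref{t.expansion}. The intermediate results are proved in Sections \ref{s.step} and \ref{s.profile}. Theorems \ref{t.holder} and \ref{t.fichera} are proved in Sections \ref{s.holder} and \ref{s.fichera}.

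\subsection{Notation}\label{s.notation}

Points are $z=(t,x,v)$, the norm $|z|$ and the balls $B_s(z)$ are Euclidean, and $s^\pm=\max\{\pm s,0\}$. For scalars, $\cM^+(s)=\Lambda s^+-\lambda s^-$ and $\cM^-(s)=\lambda s^+-\Lambda s^-$. A function is $C^{1,2}$ if it is $C^1$ and its Hessian in $v$ is continuous; these are our test functions.

The \emph{data} are $d,\lambda,\Lambda,b,H,\sigma,\Omega,U$, and a lower bound for the distance from the point under study to $\partial U$. The constants $c,C$, and those implied by $\lesssim$ and $\approx$, depend only on the data unless we say otherwise. Inequalities for solutions on a set are meant on its intersection with $\cD$.

\section{The strategy of the proof}\label{s.strategy}

\subsection{Boundary behavior for elliptic equations}

Suppose that $a:D^2u=0$ in a half-ball and $u=0$ on $\{x_1=0\}$. The boundary theory rests on two functions. The first is the profile $x_1$, which solves every such equation. The second is the corrector $Z=|x|^2-Cx_1^2$. It is a supersolution of every such equation, it is positive on the part of the unit sphere near the wall, and it has higher degree than the profile.

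Comparison with $mx_1\pm\mu Z$ gives the Lipschitz bound and Hopf's lemma. If $mx_1\le u\le Mx_1$, then the weak Harnack inequality and the same barriers shorten the interval $[m,M]$ in a smaller half-ball. Iterating gives Krylov's theorem.

\subsection{Basic ideas in the kinetic setting}

\subsubsection*{The profile}
No single profile serves all kinetic equations, so we must solve $w\phi_\xi=\cM^\pm(\phi_{ww})$. The key observation is that the profile should increase with the distance to the wall. Then $\phi_{ww}$ has the sign of $w$, and the nonlinear equation becomes a linear one whose coefficient jumps at $w=0$. That equation can be solved exactly.

\subsubsection*{The corrector}
The profile $\lo$ has degree less than one, so its power of degree one is a strict subsolution. The strictness degenerates near $\gamma_-$, where we recover it from transport, using $Y\xi=w>0$. The resulting corrector gains $1/r$. This exceeds the errors due to curvature, drift, and localization, so no loss occurs in the exponent.

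\subsubsection*{The iteration}
Near $\gamma_-$, solutions of different equations decay at different exponential rates, so we cannot iterate multiplicative bounds. We trap $f$ between two profiles up to an additive error, and shrink the gap and the error together.

\section{Kinetic scaling and maximum principles}\label{s.kinetic}

\subsection{The Lie group structure and the wall}

As usual, let
\[
z\circ z'=(t+t',x+x'+t'v,v+v'),\qquad\delta_\rho z=(\rho^2t,\rho^3x,\rho v).
\]
We use the two-sided cylinders $Q_\rho=\{|t|<\rho^2,\,|x|<\rho^3,\,|v|<\rho\}$ and $Q_\rho(z)=z\circ Q_\rho$. The wall enters through the relations
\begin{equation}\label{e.wall}
Y\xi=w,\qquad\nabla_v\xi=0,\qquad\nabla_vw=e,\qquad D_v^2w=0,\qquad|Yw|\lesssim1 .
\end{equation}
Thus any function $\Theta(\xi,w)$ satisfies
\begin{equation}\label{e.reduce}
L^\pm\Theta=w\Theta_\xi-\cM^\pm(\Theta_{ww})+O\big((b+|Yw|)|\Theta_w|\big).
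\end{equation}
We also use that $L^+(W_1+W_2)\ge L^+W_1+L^+W_2$ and $L^-W=-L^+(-W)$.

For $z$ near $\gamma_0$, let $\pi z=(t,x-\xi e,v-we)\in\gamma_0$. Then
\begin{equation}\label{e.proj}
|z-\pi z|\lesssim r(z),\qquad Q_\rho(z)\subset Q_{C(\rho+r(z))}(\pi z).
\end{equation}

Given $z_0\in\gamma_0$, rotate so that $e(x_0)=e_1$. To work \emph{at scale $\rho$} means to pull back by $z\mapsto z_0\circ\delta_\rho z$ and to rename $\rho^{-3}\xi$, $\rho^{-1}w$, $\rho^{-1}r$, $\rho b$ as $\xi,w,r,b$. The relations \eqref{e.wall} persist. Since $v_0\cdot e_1=0$, Taylor's formula gives, for fixed $R$ and small $\rho$,
\begin{equation}\label{e.flat}
|\xi-x_1|+|w-v_1|+|Yw|+b\le C_R\,\rho\ \text{ in }Q_R,\qquad r\lesssim\theta\ \text{ in }Q_\theta\ \text{ for }\theta\le1 .
\end{equation}

\subsection{Comparison and positivity}

The next two lemmas hold at every scale.

\begin{Lemma}\label{l.comparison}
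Let $G$ be open, with $\overline G\subset U$. Let $u,W$ be continuous on $\overline G\cap\cD$, with $W\in C^{1,2}$ and $L^+u\le h\le L^+W$ in $G\cap\{\xi>0\}$. If $u\le W$ on $\partial G$ and on $G\cap\overline{\gamma_-}$, then $u\le W$ in $G$. The symmetric statement holds for $L^-$.
\end{Lemma}

\begin{proof}
Suppose not, and let $t_1=\inf_Gt$. For small $\eps>0$, the function $g=u-W-\eps(t-t_1)$ has a maximum $M>0$. The compact set $\{g\ge M/2\}$ misses $\partial G$ and $\overline{\gamma_-}$. Hence there is $\xi_0>0$ such that $w<0$ at its points with $\xi\le\xi_0$.

Take a smooth nonincreasing $p(\xi)$ that vanishes for $\xi\ge\xi_0$ and tends to $\infty$ as $\xi\to0$. For small $\eps'>0$, the function $g-\eps'p(\xi)$ has a maximum larger than $M/2$ at a point of $G\cap\{\xi>0\}$. There $Yp=wp'\ge0$. The viscosity inequality then gives $L^+W+\eps\le h$, a contradiction.
\end{proof}

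\begin{Lemma}\label{l.outgoing}
Let $g\ge0$ satisfy $L^-g\ge0$, and let $z_1\in\cD$ have $w(z_1)\le-c_1<0$. For all small $s$, depending on $c_1$ and the data,
\[
g(z_1)\ge\tfrac12\inf\{g(z):z\in Q_s(z_1),\ \xi(z)\ge s^3\}.
\]
\end{Lemma}

\begin{proof}
Define $W(z_1\circ\delta_sz)=\frac12-C_*t-|x|^2-|v|^2$, where $C_*\ge1$ is so large that $L^-W\le0$ in $Q_s(z_1)$. Let $G$ be the set where $W>0$ and $t>-t_*:=-1/(2C_*)$. For small $s$, we have $G\subset Q_s(z_1)\subset\{w<0\}$. On the bottom of $G$, we have $W\le1$ and $\xi\ge c_1t_*s^2-Cs^3\ge s^3$. On the rest of $\partial G$, we have $W=0$. Apply Lemma \ref{l.comparison}.
\end{proof}

Let $Q^-=\{|t+9|\le\frac12,\,|x|\le1,\,|v|\le1\}$. The following interior estimate is derived from \cite{HZ,LMMNSZ} in Appendix \ref{s.app}.

\begin{Lemma}\label{l.harnack}
Let $b\le1$. There is $R_0\ge4$, and for each $\mu>0$ there is $c>0$, with the following property. Suppose that $t_0>0$ and that $g\ge0$ is continuous, with $L^-g\ge0$ in $Q_{R_0}\cap\{t<t_0\}$. If $|\{g\ge1\}\cap Q^-|\ge\mu$, then $g\ge c$ in $Q_{1/2}\cap\{t<t_0\}$.
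\end{Lemma}

By the usual decay of oscillation, bounded functions with $L^+g\le h$ and $L^-g\ge-h$ satisfy interior H\"older estimates, uniformly up to the final time $t_0$.

\section{Statement of the main propositions and proof of the main theorems}\label{s.main}

\subsection{The main propositions and lemmas}

We begin with the profile and the corrector. The proofs are in Section \ref{s.profile}. Homogeneity refers to the dilations $(\xi,w)\mapsto(\rho^3\xi,\rho w)$.

\begin{Proposition}\label{p.profile}
Let $A,B\in[\lambda,\Lambda]$ and $\alpha=\alpha(A/B)$. There is a continuous function $\phi=\phi_{A,B}$ on $\{\xi\ge0\}$ that is homogeneous of degree $\alpha$, is $C^{1,2}$ away from the origin, and satisfies \eqref{e.asymp}. It vanishes on the ray $\{\xi=0,\,w\ge0\}$, and $\phi,\phi_\xi,-\phi_w>0$ off this ray. Moreover,
\begin{gather}
w\phi_\xi=A(\phi_{ww})^+-B(\phi_{ww})^-,\label{e.ode}\\
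\phi\lesssim(\xi^{1/3}+w^-)|\phi_w|,\qquad|\phi_w|\lesssim(\xi^{1/3}+w^-)^2\phi_\xi,\qquad w|\phi_w|\le3\xi\phi_\xi,\label{e.ratios}\\
0\le\phi(\xi+\tau^3,w)-\phi(\xi,w)\le\tau^\alpha\qquad\text{for }\tau\ge0.\label{e.shift}
\end{gather}
\end{Proposition}

In particular, $\up$ and $\lo$ solve $w\phi_\xi=\cM^+(\phi_{ww})$ and $w\phi_\xi=\cM^-(\phi_{ww})$, respectively. Also, $\Phi_m$ solves \eqref{e.ode} for every $m\in\R$.

\begin{Lemma}\label{l.corrector}
Let $p=1/(1-\alpha_*)>1$. For small $\eps_0>0$, the function $P=\eps_0\,\xi r^{-2}-\lo^{\,p}$ satisfies
\[
wP_\xi-\cM^+(P_{ww})\gtrsim1/r,\qquad|P|\lesssim r,\qquad|P_w|\lesssim1 .
\]
It vanishes on $\{\xi=0,\,w\ge0\}$, and $\up+P\ge0$ when $r$ is small.
\end{Lemma}

The next result is one step of the iteration. In the setting of Theorem \ref{t.expansion}, assume that $f(z_0)=0$, take $\beta$ as in (a) or (b), and let
\[
u_\rho(z)=\rho^{-\beta}f(z_0\circ\delta_\rho z),\qquad\kappa=\sigma\alpha_*/3 .
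\]

\begin{Proposition}\label{p.step}
There are $R,C_0\ge2$, $c_0\in(0,1)$, and a compact box $S\subset Q_R\cap\{x_1\ge1\}$ such that the following holds at every small scale $\rho$. Let $m\in\R$ and $\eta\ge0$, and suppose that $u_\rho\ge\Phi_m-\eta$ in $Q_R$. Let $\theta\in(0,1]$.
\begin{enumerate}
\item[(i)] In $Q_\theta$, we have $u_\rho\ge\Phi_{m-C_0\eta}-C_0\theta\eta-C_0\rho^\kappa(|m|+\eta+h)$.
\item[(ii)] Suppose also that $u_\rho\ge\Phi_m+k$ on at least half of $S$, where $k\ge C_0\eta$. Then, in $Q_\theta$, we have $u_\rho\ge\Phi_{m+c_0k}-C_0\theta k-C_0\rho^\kappa(|m|+k+h)$.
\end{enumerate}
The symmetric statements hold for upper bounds.
\end{Proposition}

\subsection{Proof of Theorem \ref{t.main}}

\begin{proof}
Sharpness follows from \eqref{e.ode}. For $\up$, take $a=\Lambda\,\mathrm{Id}$ where $v_1>0$ and $a=\lambda\,\mathrm{Id}$ elsewhere. For $\lo$, exchange the two values. In part (i) we may assume that $\|f\|+h\le1$. In part (ii), the constants $c$ may depend on $f$.

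\medskip\noindent\textbf{Step one: the upper bound at the grazing set.}
For $z_1\in\gamma_0$ near $z_0$, let $W=\up+P+|z-z_1|^2$. By \eqref{e.reduce} and Lemma \ref{l.corrector}, there is a small $s$, independent of $z_1$, such that
\[
L^+W\ge\frac cr-Cr^{\alpha_*-1}-C\ge1\quad\text{and}\quad W\ge|z-z_1|^2\qquad\text{in }B_s(z_1).
\]
Lemma \ref{l.comparison} gives $f\le s^{-2}W$ in $B_s(z_1)$. Choosing $z_1=\pi z$ and using \eqref{e.proj}, we find $f(z)\lesssim r^{\alpha_*}$ near $z_0$.

\medskip\noindent\textbf{Step two: the lower bound for $w\le0$.}
In the same way, $W=\lo-P-|z-z_1|^2$ satisfies $L^-W\le0$ in $B_s(z_1)$, and $W\le0$ on $\overline{\gamma_-}$. At points of $\partial B_s(z_1)$ where $W>0$, we have $\lo+\lo^{\,p}\ge s^2$. These points lie in a compact set that is independent of $z_1$ and misses $\overline{\gamma_-}$. By Lemma \ref{l.outgoing}, $f$ is positive on $\gamma_+$, so it has a positive minimum on this set. Hence $f\ge cW$ in $B_s(z_1)$.

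Choosing $z_1=\pi z$ gives $f\ge c(\lo-Cr)$. Where $w\le0$, we have $\lo\approx r^{1-\alpha_*}$. Thus $f\ge c\lo$ there, near $z_0$.

\medskip\noindent\textbf{Step three: bending the profile.}
It remains to treat $w>0$ with $h=0$. Additive cutoffs would destroy the exponential decay, so we localize inside the argument of the profile. For $y\in C^{1,2}$, let
\[
J=|\nabla_vy|^2,\qquad I=|Yy|+b|\nabla_vy|+d\Lambda\|D_v^2y\| .
\]
Fix $N\ge1$, and consider points where $0<\xi<\eps^3$ and $y>-\eps$. If $\eps$ is small depending on $N$, then \eqref{e.ratios} gives $N\phi\le|\phi_w|$ at $(\xi,y)$. Since $\phi_w<0$, the functions $\Theta^\pm(\xi,y)=e^{\pm Ny}\phi(\xi,y)$ satisfy
\[
e^{-Ny}\Theta^+_{yy}\le\phi_{ww}-N|\phi_w|,\qquad e^{Ny}\Theta^-_{yy}\ge\phi_{ww}+N|\phi_w|,\qquad e^{\mp Ny}|\Theta^\pm_y|\le2|\phi_w| .
\]
The chain rule and \eqref{e.ode} now give, with the profiles evaluated at $(\xi,y)$,
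\begin{align}
e^{-Ny}L^+\big(e^{Ny}\up\big)&\ge(w-Jy)\up_\xi+(\lambda NJ-2I)|\up_w|,\label{e.bendup}\\
e^{Ny}L^-\big(e^{-Ny}\lo\big)&\le(w-Jy)\lo_\xi-(\lambda NJ-2I)|\lo_w|.\label{e.bendlo}
\end{align}
Let $\ell=|t-t_0|^2+|x-x_0|^2+|v-we-v_0|^2$, and note that $e\cdot\nabla_v\ell=0$. Decrease $s\le\frac12$ so that the bounds of steps one and two hold where $\ell\le s^2$ and $|w|\le s$.

\medskip\noindent\textbf{Step four: the upper bound for $w>0$.}
Let $q=\chi(\ell)^2$, where $\chi$ is smooth, vanishes near $0$, and has $\chi(s^2)=1$. Then $|\nabla_vq|^2\lesssim q$, so we can fix $\bar w\in(0,s]$ with $\bar w|\nabla_vq|^2\le q$. Take a smooth $j(w)$ with $j(w)=w$ near $0$, $|j'|\le1$, and $j(\bar w)<0$. Let $y=j(w)-q$, so that $J=(j')^2+|\nabla_vq|^2$.

On the compact set $\{0\le w\le\bar w,\ \ell\le s^2\}$, we have $w-Jy\ge0$. This is clear if $y\le0$, and otherwise
\[
Jy\le(1+|\nabla_vq|^2)(w-q)\le w .
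\]
Since $j'(0)=1$, the functions $J$ and $w-Jy$ have no common zero. Hence their sum is bounded below. Also, $I$ is bounded. Let
\[
G=\{0<w<\bar w,\ \ell<s^2,\ \xi<\eps^3,\ y>-\eps\}.
\]
In $G$, we have $\up_\xi\gtrsim\eps^{-2}|\up_w|$ by \eqref{e.ratios}. Taking $N$ large and then $\eps$ small, we see from \eqref{e.bendup} that $W=e^{Ny}\up(\xi,y)$ satisfies $L^+W\ge0$ in $G$.

For small $\eps$, we have $y<-\eps$ where $w=\bar w$ or $\ell=s^2$. So every point of $\partial G$ has $w=0$, $\xi=\eps^3$, or $y=-\eps$. In the first case $y\le0$, and $W\gtrsim\up(\xi,0)\gtrsim f$ by step one. In the other two cases $W\gtrsim1$. Lemma \ref{l.comparison} gives $f\lesssim W$ in $G$. Since $y=w$ near $z_0$, this proves (i).

\medskip\noindent\textbf{Step five: the lower bound for $w>0$.}
Now let $\chi$ be smooth and nonincreasing on $[0,\infty)$, equal to $1$ near $0$, and positive exactly on $[0,s^2)$. Set
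\[
q=\chi(\ell+w^2)^{-2}-1,\qquad y=w+q,\qquad G=\{w>0,\ \xi<\eps^3,\ \ell+w^2<s^2\}.
\]
In $G$, we have $e\cdot\nabla_vq\ge0$, so $J\ge1$ and $Jy-w\ge q$. Moreover $I\lesssim(1+q)^2$, and $\lo_\xi\ge q|\lo_w|/(3\eps^3)$ by \eqref{e.ratios}. The right side of \eqref{e.bendlo} is therefore at most
\[
-\Big(\frac{q^2}{3\eps^3}+\lambda N-C(1+q)^2\Big)|\lo_w| ,
\]
which is nonpositive if $N$ is large and then $\eps$ is small.

The subsolution $W=e^{-Ny}\lo(\xi,y)$ vanishes on $\gamma_-$ and tends to zero as $\ell+w^2\to s^2$. Where $w=0$, we have $f\ge c\lo(\xi,0)\ge cW$ by step two. Where $\xi=\eps^3$, the function $f$ has a positive minimum. Thus $f\ge cW$ in $G$. Since $y=w$ near $z_0$, this proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{t.expansion}}

\begin{proof}
We may assume that $f(z_0)=0$ and $\|f\|+h\le1$. In both cases, $1-\beta\ge\alpha_*$.

\medskip\noindent\textbf{Step one: shrinking the gap.}
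Fix $c_2\in(0,1)$ such that $\phi_\pm\ge2c_2$ on $S$ at all small scales. Put
\[
\eta_*=\frac{c_0c_2}{2C_0},\qquad\vartheta=1-\frac{c_0c_2}2 .
\]
For $\theta\le1/R$ and $\rho_0$ to be chosen, let $\rho_j=\theta^j\rho_0$ and $g_j=\vartheta^jg_0$, where $g_0=1+\eta_*^{-1}\rho_0^{-1}$. We construct $m_j$, with $m_0=0$ and $|m_{j+1}|\le|m_j|+g_j$, such that
\begin{equation}\label{e.trap}
\Phi_{m_j}-\eta_*g_j\le u_{\rho_j}\le\Phi_{m_j+g_j}+\eta_*g_j\qquad\text{in }Q_R .
\end{equation}
In case (b) we also require $m_j\ge0$. For $j=0$, \eqref{e.trap} holds by the choice of $g_0$.

Assume \eqref{e.trap} for some $j$. On $S$, the two profiles differ by at least $2c_2g_j$. So either $u_{\rho_j}\ge\Phi_{m_j}+c_2g_j$ on half of $S$, or $u_{\rho_j}\le\Phi_{m_j+g_j}-c_2g_j$ on half of $S$. Apply Proposition \ref{p.step}(ii) on that side and Proposition \ref{p.step}(i) on the other. One end of $[m_j,m_j+g_j]$ moves inward by $c_0c_2g_j$, and the other moves outward by half as much. The new interval has length $g_{j+1}$. Since $|m_j|\le g_0/(1-\vartheta)$, the additive errors in $Q_{R\theta}$ are at most $C(\theta g_j+\rho_j^\kappa g_0)$.

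Passing to scale $\rho_{j+1}$ multiplies the errors by $\theta^{-\beta}$ and turns $\Phi_m$ into $\Phi_{Tm}$, where
\[
Tm=\theta^{\alpha_+-\beta}m^+-\theta^{\alpha_--\beta}m^- .
\]
In case (a), $T$ is increasing and $1$-Lipschitz, with $T0=0$. In case (b), we first replace the lower end by its positive part, which is allowed because $f\ge0$; then $T$ fixes both ends. In either case, let $m_{j+1}$ be the image of the lower end. The new errors are at most
\[
C\theta^{\alpha_*}g_j+C\theta^{-1}\rho_0^\kappa\,\theta^{j\kappa}g_0 .
\]
Choose $\theta$ with $\theta^\kappa\le\vartheta$ and $C\theta^{\alpha_*}\le\eta_*\vartheta/2$, and then choose $\rho_0$ small. The errors are now at most $\eta_*g_{j+1}$, and the induction closes.

\medskip\noindent\textbf{Step two: identifying the coefficient.}
Define $\eps$ by $\vartheta=\theta^{2\eps}$. In the original variables, \eqref{e.trap} provides numbers $n_j$, with $n_0=0$, such that
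\[
|f-\Phi_{n_j}|\lesssim\rho_j^{\beta+2\eps}\qquad\text{in }Q_{R\rho_j}(z_0).
\]
Note that $|\Phi_n-\Phi_{\tilde n}|=|n^+-\tilde n^+|\phi_++|n^--\tilde n^-|\phi_-$. Comparing consecutive bounds on $z_0\circ\delta_{\rho_{j+1}}S$ therefore gives
\[
|n_{j+1}^\pm-n_j^\pm|\lesssim\rho_j^{2\eps-\Delta_\pm},\qquad\Delta_\pm=\alpha_\pm-\beta .
\]
In case (b), $n_j^-=0$, and only the plus sign needs attention. If $\Delta_\pm\le\eps$, then $n_j^\pm$ converges to a limit $m^\pm\lesssim1$, and $|n_j^\pm-m^\pm|\rho_j^{\Delta_\pm}\lesssim\rho_j^{2\eps}$. If $\Delta_\pm>\eps$, we set $m^\pm=0$ and observe that
\[
n_j^\pm\rho_j^{\Delta_\pm}\lesssim\sum_{i<j}\rho_i^{2\eps}(\rho_j/\rho_i)^{\eps}\lesssim\rho_j^{\eps}.
\]
At most one of $m^\pm$ is nonzero. With $m=m^+-m^-$, we obtain $|\Phi_{n_j}-\Phi_m|\lesssim\rho_j^{\beta+\eps}$ in $Q_{\rho_j}(z_0)$. This proves \eqref{e.expansion}.

\medskip\noindent\textbf{Step three: positivity in case (b).}
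Apply Proposition \ref{p.step}(ii) at a scale $\rho'$, with $m=\eta=0$ and $k=\min_Su_{\rho'}>0$. Then pass to the scale $s_0=\theta'\rho'$, where $\theta'\le1/R$. We obtain $u_{s_0}\ge\Phi_{l_0}-\eta_0$ in $Q_R$, where
\[
l_0=c_0k>0,\qquad\eta_0/l_0\lesssim(\theta')^{-\beta}\big(\theta'+(\rho')^\kappa\big).
\]
By choosing $\theta'$ and then $\rho'$, we make $\eta_0/l_0$ and $s_0$ as small as we wish.

Let $s_j=\theta^js_0$, where $C_0R\theta^{\alpha_*}\le\frac14$. As long as the $l_j$ stay positive, Proposition \ref{p.step}(i) gives $u_{s_j}\ge\Phi_{l_j}-\eta_j$ in $Q_R$, with
\[
l_{j+1}=l_j-C_0\eta_j,\qquad\eta_{j+1}\le\tfrac12\eta_j+Cs_j^\kappa l_0 .
\]
Then $\sum\eta_j\le2\eta_0+Cs_0^\kappa l_0\le l_0/(2C_0)$. Hence $l_j\ge l_0/2$ for all $j$, and $\eta_j\to0$. Comparing with \eqref{e.expansion} yields $m\ge l_0/2>0$.
\end{proof}

\section{The improvement step: Proposition \ref{p.step}}\label{s.step}

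\subsection{Spreading positivity}

Let $\bar z=(-3,(R_0^3+2)e_1,0)$ and $S=\bar z\circ Q^-$. At scale $\rho$, and for $c_1>0$, let
\[
E=\{z\in\overline{Q_1}\cap\cD:\ \xi\ge c_1\ \text{ or }\ w\le-c_1\}.
\]

\begin{Lemma}\label{l.spread}
Given $c_1$, there are $R,c,C>0$ such that the following holds at every small scale. If $g\ge0$ and $L^-g\ge-\omega$ in $Q_R\cap\{\xi>0\}$, where $\omega\ge0$, and if $g\ge k$ on half of $S$, then $g\ge ck-C\omega$ on $E$.
\end{Lemma}

\begin{proof}
After adding $\omega(t+R^2)$ and dividing by $k$, we may assume that $\omega=0$ and $k=1$. We may also take $b=1$. Call $z\in\{x_1>0\}$ \emph{good} if there are a neighborhood $N$ of $z$, a compact set $K\subset\{x_1>0\}$, and $c>0$ with this property: every nonnegative supersolution near $K$ that is at least $1$ on half of $S$ is at least $c$ on $N$.

By Lemma \ref{l.harnack}, $\bar z$ is good. By the same lemma, $z$ is good whenever, for some $s\le1$, the interior of $z\circ\delta_sQ^-$ contains a good point and $\overline{Q_{sR_0}(z)}\subset\{x_1>0\}$. A smooth curve $z(t)=(t,x(t),\dot x(t))$ satisfies
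\[
z(t-9s^2)=z(t)\circ\delta_s\big(-9,O(s),O(s)\big).
\]
So goodness passes forward, in finitely many steps, along any such curve in $\{x_1>0\}$. These curves join $\bar z$ to every point with $t>-3$ and $x_1>0$. Hence all those points are good.

Fix a small $s$ as in Lemma \ref{l.outgoing}, with $s^3\le c_1$. Cover $\overline{Q_2}\cap\{t\ge-2,\ x_1\ge s^3/2\}$ by finitely many neighborhoods $N$. If $R$ is large and then $\rho$ is small, \eqref{e.flat} shows that the associated sets $K$ lie in $Q_R\cap\{\xi>0\}$. Thus $g\ge c$ on $\overline{Q_2}\cap\{t\ge-2,\ \xi\ge s^3\}$. Lemma \ref{l.outgoing} handles the remaining points of $E$.
\end{proof}

\subsection{The proof of Proposition \ref{p.step}}

\begin{proof}
Write $u=u_\rho$ and $\omega=\rho^\kappa(|m|+\eta+k+h)$, with $k=0$ in case (i). The statements for upper bounds follow by passing to $-f$ and $-F(z,-M)$, which exchanges $A$ and $B$.

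\medskip\noindent\textbf{Step one: freezing the coefficients.}
Let $|m'|\lesssim|m|+\eta+k$. Put $\tau=\rho^{\sigma/3}$ and $\Phi^\tau_{m'}=\Phi_{m'}(\xi+\tau^3,w)$. By \eqref{e.shift}, we have $|\Phi^\tau_{m'}-\Phi_{m'}|\lesssim\omega$. By homogeneity, the first two $w$-derivatives of $\Phi^\tau_{m'}$ are $O(|m'|\tau^{-2})$.

The Hessian $D_v^2\Phi^\tau_{m'}$ is a multiple of $e\otimes e$, and $F(z,s\,e\otimes e)=A(z)s^+-B(z)s^-$. In $Q_R$, the functions $A$ and $B$ are within $O(\rho^\sigma)$ of their frozen values. Thus \eqref{e.ode} and \eqref{e.flat} give
\[
|Y\Phi^\tau_{m'}-F(z,D_v^2\Phi^\tau_{m'})|+b|\nabla_v\Phi^\tau_{m'}|\lesssim|m'|\rho^\sigma\tau^{-2}\lesssim\omega .
\]
The source and the inflow data of $u$ are $O(h\rho^\sigma)$, since either $\beta\le\frac12$ or $h=0$. By \eqref{e.F}, we conclude that, in $Q_R$,
\begin{equation}\label{e.frozen}
L^-(u-\Phi^\tau_{m'})\ge-C\omega,\qquad\text{and}\qquad u-\Phi^\tau_{m'}\ge-C\omega\ \text{ on }\overline{\gamma_-}.
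\end{equation}

\medskip\noindent\textbf{Step two: the barrier.}
Let $Z=P+c'|z|^2$. For small $c'$ and $\rho$, Lemma \ref{l.corrector} and \eqref{e.flat} give $L^+Z\ge0$ in $Q_1$. Also, $Z\ge0$ on $\overline{\gamma_-}$ and $|Z|\lesssim\theta$ in $Q_\theta$. Suppose that, for some $\mu\ge0$,
\begin{equation}\label{e.goal}
u\ge\Phi_{m'}-\mu Z-C\omega\qquad\text{on }\partial Q_1 .
\end{equation}
By \eqref{e.frozen}, we can compare $u-\Phi^\tau_{m'}$ with $-\mu Z-C\omega(t+2)$ in $Q_1$. This yields
\[
u\ge\Phi_{m'}-C\mu\theta-C\omega\qquad\text{in }Q_\theta .
\]
It remains to choose $m'$ and $\mu$ so that \eqref{e.goal} holds.

Fix $c_1$ with $\lo(c_1,-c_1)^p\le c'/2$, and take $R$ from Lemma \ref{l.spread}. By the monotonicity of $\lo$, we have $Z\ge c'/2$ on $\partial Q_1\setminus E$. For $m_2\ge m_1$, the difference $\Phi_{m_2}-\Phi_{m_1}$ lies between $0$ and $C(m_2-m_1)$ in $\overline{Q_1}$, and it is at least $c(m_2-m_1)$ on $E$.

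\medskip\noindent\textbf{Step three: the choice of parameters.}
In case (i), take $\mu=2\eta/c'$ and $m'=m-C_1\eta$. Then \eqref{e.goal} holds off $E$ because $\mu Z\ge\eta$ there. It holds on $E$ if $C_1$ is large.

In case (ii), apply Lemma \ref{l.spread} to $u-\Phi_m^\tau+\eta+C\omega$. If $k/\eta$ is large, we obtain $u\ge\Phi_m+c_3k-C\omega$ on $E$, for some $c_3>0$. Take $\mu=c_4k$, where $c_4\sup_{Q_1}|Z|\le c_3/2$. Take $m'=m+c_0k$, with $c_0$ so small that
\[
\Phi_{m'}-\Phi_m\le k\min\{c_3/2,\ c_4c'/4\}\qquad\text{in }\overline{Q_1}.
\]
Then \eqref{e.goal} holds on $E$. It holds off $E$ provided that $\eta\le c_4c'k/4$. Taking $C_0$ large completes the proof in both cases.
\end{proof}

\section{The profile and the corrector}\label{s.profile}

\begin{proof}[Proof of Proposition \ref{p.profile}]
Let $\nu=\alpha/3\in(0,\frac13)$, $a_+=A$, and $a_-=B$. Set $\phi(\xi,0)=\xi^\nu$ and, for $\pm w>0$,
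\begin{equation}\label{e.formula}
\phi(\xi,w)=\int_0^\infty\big((\xi\mp y)^+\big)^\nu\,k(y,w)\,dy,\qquad
k(y,w)=\frac{|w|\,y^{-4/3}\,e^{-|w|^3/(9a_\pm y)}}{\Gamma(\frac13)(9a_\pm)^{1/3}} .
\end{equation}
The integral converges because $\nu<\frac13$. With $\zeta=|w|^3/(9a_\pm\xi)$, a change of variables gives
\begin{equation}\label{e.gamma}
\phi=\frac{\xi^\nu}{\Gamma(\frac13)}\int_0^\infty\big((1\mp\zeta/s)^+\big)^\nu s^{-2/3}e^{-s}\,ds .
\end{equation}
The same change of variables shows that $k(\cdot,w)$ is a probability density, which gives \eqref{e.shift}. From these formulas, $\phi$ is continuous and homogeneous, it vanishes on $\{\xi=0,\,w\ge0\}$, and it is positive elsewhere. As $k$ vanishes to infinite order at $y=0$, the function $\phi$ is smooth up to $\xi=0$ when $w\ne0$.

A direct computation shows that $|w|k_y=a_\pm k_{ww}$. Integrating by parts in \eqref{e.formula}, we get
\begin{equation}\label{e.linear}
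w\phi_\xi=a_\pm\phi_{ww}\qquad\text{for }\pm w>0 .
\end{equation}

Next we match the two sides. Differentiating \eqref{e.gamma} and substituting $y=\zeta/s$ gives
\begin{equation}\label{e.phiw}
\phi_w=-\frac{\alpha\,\xi^{\nu-1/3}}{\Gamma(\frac13)(9a_\pm)^{1/3}}\,I_\pm(\zeta),\qquad
I_\pm(\zeta)=\int_{\{y>0,\ 1\mp y>0\}}(1\mp y)^{\nu-1}y^{-1/3}e^{-\zeta/y}\,dy .
\end{equation}
The numbers $I_\pm(0)$ are Beta integrals. By the reflection formula and \eqref{e.alpha},
\begin{equation}\label{e.match}
\frac{I_+(0)}{I_-(0)}=\frac{\Gamma(\nu)\Gamma(1-\nu)}{\Gamma(\frac23+\nu)\Gamma(\frac13-\nu)}=\frac{\sin\pi(\frac13-\nu)}{\sin\pi\nu}=\Big(\frac AB\Big)^{1/3}.
\end{equation}
Hence $\phi_w$ is continuous across $w=0$. So is $\phi_\xi$, by Euler's identity $3\xi\phi_\xi+w\phi_w=\alpha\phi$, and then so is $\phi_{ww}$, by \eqref{e.linear}. The signs of $\phi_\xi$ and $\phi_w$ follow from \eqref{e.formula}, \eqref{e.phiw}, and Euler's identity. Since $\phi_\xi>0$, the derivative $\phi_{ww}$ has the sign of $w$. Thus \eqref{e.linear} is \eqref{e.ode}.

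For $w>0$, substituting $s\mapsto\zeta+s$ in \eqref{e.gamma} gives
\[
\phi=\frac{\xi^\nu e^{-\zeta}}{\Gamma(\frac13)}\int_0^\infty s^\nu(s+\zeta)^{-\nu-2/3}e^{-s}\,ds .
\]
This proves \eqref{e.asymp} for $w^3\ge\xi$. The last integral decreases in $\zeta$, so $|\phi_w|\ge w^2\phi/(3A\xi)$. Euler's identity gives $w|\phi_w|\le3\xi\phi_\xi$. These two inequalities imply \eqref{e.ratios} for $w^3\ge\xi$. For $w^3\le\xi$, the remaining bounds follow from homogeneity and positivity on the compact set $\{r=1,\ w^3\le\xi\}$. The formulas depend continuously on $(A,B)$, so all constants are uniform on $[\lambda,\Lambda]^2$.
\end{proof}

Suppose instead that we take $3\nu=\alpha(B^2/A^2)$ in \eqref{e.formula}. The ratio in \eqref{e.match} becomes $(B/A)^{2/3}$, and then the flux $a_\pm\phi_w$ is continuous. With $A=\lambda$ and $B=\Lambda$, this is the weak solution of a divergence form equation mentioned in the introduction.

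\begin{proof}[Proof of Lemma \ref{l.corrector}]
The function $P$ is homogeneous of degree one and $C^1$ away from the origin, which gives the bounds on $P$ and $P_w$. For the differential inequality it suffices to consider the arc $\{r=1,\ \xi\ge0\}$. Write $\mathcal N\Theta=w\Theta_\xi-\cM^+(\Theta_{ww})$; this operator is superadditive. Since $w\lo_\xi=\cM^-(\lo_{ww})$,
\[
\mathcal N(-\lo^{\,p})\ge\lambda p(p-1)\,\lo^{\,p-2}\,\lo_w^2 .
\]
The right side is continuous and positive on the arc away from the endpoint $(0,1)$. The function $\mathcal N(\xi r^{-2})$ is continuous on the whole arc and equals $1$ at that endpoint. Hence $\mathcal NP\gtrsim1$ on the arc if $\eps_0$ is small.

By \eqref{e.asymp}, we have $P\ge0$ where $w^3\ge C\xi$, for some large $C$. Elsewhere $\up\gtrsim r^{\alpha_*}$ and $|P|\lesssim r$. So $\up+P\ge0$ for small $r$.
\end{proof}

\section{Regularity up to the boundary: Theorem \ref{t.holder}}\label{s.holder}

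We need an interior estimate for equations with frozen coefficients.

\begin{Lemma}\label{l.lip}
Let $F=F(M)$ satisfy \eqref{e.F}, and let $|u|\le1$ solve $Yu=F(D_v^2u)$ in $Q_s\cap\{t<0\}$. Then $u$ is Lipschitz in $(x,v)$ on $Q_{s/2}\cap\{t<0\}$, with a constant depending only on $d,\lambda,\Lambda,s$.
\end{Lemma}

\begin{proof}
The difference $g$ of two solutions satisfies $L^+g\le0\le L^-g$ with $b=0$. Indeed, subtract the inf-convolution of one from the sup-convolution of the other. The result is semiconvex and, as in Appendix \ref{s.app}, satisfies $L^+\le o(1)$ almost everywhere. By Jensen's lemma \cite{CIL}, it does so in the viscosity sense, and we pass to the limit.

The translations $(x,v)\mapsto(x+x'+tv',v+v')$ preserve the equation. So the interior H\"older estimate applies to difference quotients along each one-parameter group of them. Applying it finitely many times, as in \cite[Lemma 5.6 and Corollary 5.7]{CC}, bounds the first order quotients. These translations span every time slice.
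\end{proof}

\begin{proof}[Proof of Theorem \ref{t.holder}]
Assume that $\|f\|+h\le1$. Fix $z_1$, write $\xi_1,w_1,r_1$ for the values of $\xi,w,r$ there, and let $\omega(\rho)=\osc_{Q_\rho(z_1)\cap\cD}f$. Let $\eps>0$ be a small constant, chosen below. For $\rho\ge\eps r_1$, we have $\omega(\rho)\lesssim\rho^\beta$. When $\rho$ is small, this follows from Theorem \ref{t.expansion} at $\pi z_1$ and \eqref{e.proj}; otherwise it is trivial.

We claim that there are $\theta_2<\theta_1<1$ such that, for each $\rho\le\eps r_1$,
\begin{equation}\label{e.decay}
\omega(\theta\rho)\le\theta^{3/4}\big(\omega(\rho)+\eps^{-1}\rho^{1/2}\big)\qquad\text{for some }\theta\in\{\theta_1,\theta_2\}.
\end{equation}
Since $\beta\le\frac12$, iterating \eqref{e.decay} from $\rho=\eps r_1$ proves the theorem.

Define
\[
u(z)=\frac{f(z_1\circ\delta_\rho z)-f(z_1)}{\omega(\rho)+\eps^{-1}\rho^{1/2}} .
\]
On $Q_1$, the oscillation of $u$ is at most $1$. Its drift, its source, and the oscillation of its inflow data are $O(\eps)$, and the oscillation of $F$ in $z$ is $O(\eps^\sigma)\|M\|$. Moreover,
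\[
\xi(z_1\circ\delta_\rho z)=\xi_1+\rho^2w_1t+O(\rho^3),\qquad w(z_1\circ\delta_\rho z)=w_1+O(\rho).
\]
If $Q_1$ meets the wall, then $\xi_1\lesssim\eps^2r_1^3$, so $|w_1|\ge r_1/2\ge\rho/(2\eps)$. In that case $w$ has the sign of $w_1$ throughout $Q_1$, and the domain is given there by
\begin{equation}\label{e.slab}
t_*+t\operatorname{sgn}w_1+O(\eps)\ge0,\qquad t_*=\xi_1/(\rho^2|w_1|)\ge0 .
\end{equation}

\medskip\noindent\textbf{Case one: $Q_{\theta_1}$ contains a point $z'$ of $\gamma_-$.}
If $\eps\ll\theta_1^2$, then \eqref{e.slab} shows that $t\ge-2\theta_1^2$ in the domain. Lemma \ref{l.comparison} gives
\[
|u-u(z')|\le C\eps+C(t+2\theta_1^2)+|x|^2+|v|^2\qquad\text{in }Q_1 .
\]
So the oscillation in $Q_{\theta_1}$ is at most $C\theta_1^2$. We fix $\theta_1$ so that this is at most $\theta_1^{3/4}$.

\medskip\noindent\textbf{Case two: $Q_{\theta_1}$ misses $\gamma_-$.}
By \eqref{e.slab}, the set $Q_{\theta_1}\cap\{t<-C\eps\}$ lies in the interior of the domain. Consider any sequence of such functions $u$ with $\eps\to0$. By the interior H\"older estimate and the stability of viscosity solutions, a subsequence converges locally uniformly in $Q_{\theta_1}\cap\{t<0\}$ to a function as in Lemma \ref{l.lip}.

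Given $\theta_2<\theta_1/2$, let $z'=(-\theta_2^2,0,0)$. It follows that, for small $\eps$,
\[
|u-u(z')|\le C(|x|+|v|)+\theta_2\qquad\text{on }Q_{\theta_1/2}\cap\{t=-\theta_2^2\},
\]
where $C$ does not depend on $\theta_2$. If $\theta_2$ is small, Lemma \ref{l.comparison} in $Q_{\theta_1/2}\cap\{t>-\theta_2^2\}$ gives
\[
|u-u(z')|\le C\theta_2+\theta_2^{-1}\big(|x|^2+|v|^2+C(t+\theta_2^2)\big),
\]
because the right side exceeds $1$ on the sides and on the top. So the oscillation in $Q_{\theta_2}$ is at most $C\theta_2$. Choose $\theta_2$ so that this is at most $\theta_2^{3/4}$, and finally choose $\eps$. This proves \eqref{e.decay}.
\end{proof}

\section{Fichera's problem: Theorem \ref{t.fichera}}\label{s.fichera}

\begin{proof}
Embed the manifold in a Euclidean space, and take $\mu\ge1$. Constants may now depend on $D$, the vector fields, $\mu$, and $k$. Tangency gives $X_i\xi=O(\xi)$ and $X_i^2\xi=O(\xi)$ for $i\ge1$. Multiply $\xi$ by a positive function equal to $(\sum(X_iw)^2)^{-1/2}$ near the junction, and update $w=X_0\xi$ accordingly. Then $\sum(X_iw)^2=1+O(r)$.

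Let $\Theta(\xi,w)$ be homogeneous of degree $j$ and smooth away from the origin. For small $r$, the chain rule gives
\[
\cA\Theta=w\Theta_\xi-\Theta_{ww}+O(r^{j-1}).
\]
Take $\lambda=\Lambda=1$, so that $\phi=\phi_{1,1}$ and $P=\eps_0\xi r^{-2}-\phi^2$. Both are smooth across $w=0$, since $\phi(1,\cdot)$ solves a regular linear ODE. Thus $|\cA\phi|\lesssim r^{-1/2}$ and $\cA P\gtrsim1/r$ for small $r$.

\medskip\noindent\textbf{Step one: decay at $\Sigma$.}
Let $\bar y\in\Sigma$. If $w(\bar y)$ is below a small fixed threshold, let $W=\phi+P+|y-\bar y|^2$. Otherwise, let $W=N\xi+|y-\bar y|^2$ with $N$ large. In both cases, there is a uniform $s>0$ such that
\[
\cA W\ge1\quad\text{and}\quad|y-\bar y|^2\le W\lesssim|y-\bar y|^{1/6}\qquad\text{in }D\cap B_s(\bar y).
\]
For the last bound we used $\phi\lesssim\xi^{1/6}+(w^-)^{1/2}$ and $P\lesssim\xi^{1/3}$. Let $\tau_s$ be the exit time from $B_s(\bar y)$. By It\^o's formula,
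\[
\E(\tau\wedge\tau_s)+s^2\,\mathbb P(\tau_s<\tau)\le W(y).
\]
Hence $|u(y)|\lesssim\operatorname{dist}(y,\Sigma)^{1/6}$.

\medskip\noindent\textbf{Step two: coupling.}
We use the classical argument from \cite{Fre}. The process $\log\xi(y_t)$ has bounded diffusion coefficients, and its drift $-w/\xi+O(1)$ is bounded below while $w<0$. So the diffusion can leave $D$ only through $\Sigma$.

Drive two copies $y_t,y_t'$, started at $y,y'\in D$, by the same noise. The coefficients are Lipschitz, so $e^{-\mu_0t}|y_t-y_t'|^2$ is a supermartingale for some $\mu_0>0$. So is its twelfth root. Let $T$ be the first time at which either copy exits. If $\mu>\mu_0/12$, the strong Markov property and step one give
\[
|u(y)-u(y')|\lesssim\E\int_0^Te^{-\mu t}|y_t-y_t'|^{1/6}\,dt+\E\big[e^{-\mu T}|y_T-y_T'|^{1/6};\,T<\infty\big]\lesssim|y-y'|^{1/6}.
\]

\medskip\noindent\textbf{Step three: optimality.}
Let $k>0$, and let $\bar y$ lie in the junction. For small $s$ and large $N$, the function $W=\phi-P-N|y-\bar y|^2$ is nonpositive on $\Sigma$ and on $\partial B_s(\bar y)$. It also satisfies $(\cA+\mu)W\le C$ in $D\cap B_s(\bar y)$. It\^o's formula gives $W\lesssim u$. Along the inner normal at $\bar y$, we have $w=O(\xi)$, so $W\approx\xi^{1/6}$ for small $\xi$. Since $u(\bar y)=0$, no larger exponent is possible.
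\end{proof}

\appendix

\section{The weak Harnack inequality for viscosity supersolutions}\label{s.app}

We quote two results, with time reversed where necessary. Part (a) is the kinetic Aleksandrov-Krylov estimate \cite[Section 2]{HZ}; see also \cite[Theorem 1.1]{LMMNSZ}. Part (b) is \cite[Theorem 1.1(i)]{HZ}.

\begin{Theorem}\label{t.cited}
Let $\cK=Y-a:D_v^2-\mathbf b\cdot\nabla_v$, where $a$ and $\mathbf b$ are smooth, have bounded derivatives, and satisfy \eqref{e.bounds} with $b=1$. There are $p_1<\infty$, $p_0>0$, and $R_1$, depending only on $d,\lambda,\Lambda$, such that the following hold.
\begin{enumerate}
\item[(a)] Let $k\ge0$ be smooth and compactly supported in $\{|t|<T\}$. The bounded solution of $\cK u=k$ that vanishes for $t\le-T$ satisfies $0\le u\le C(d,\lambda,\Lambda,T)\|k\|_{L^{p_1}}$.
\item[(b)] If $g\ge0$ is smooth and $\cK g\ge0$ in $Q_{R_1}$, then $\big(\int_{Q^-}g^{p_0}\big)^{1/p_0}\le C(d,\lambda,\Lambda)\inf_{Q_{1/2}}g$.
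\end{enumerate}
\end{Theorem}

\begin{proof}[Proof of Lemma \ref{l.harnack}]
Take $R_0=R_1+4$. The function $\min\{1,g+\eps/(t_0-t)\}$, extended by $1$ for $t\ge t_0$, is a continuous supersolution in $Q_{R_0}$. Since $\eps>0$ is arbitrary, it suffices to extend (b) to bounded continuous $g\ge0$ with $L^-g\ge0$ in $Q_{R_0}$.

Let $g_\eps(z)=\inf_{z'}\{g(z')+|z-z'|^2/(2\eps)\}$. This function is Lipschitz and semiconcave on $Q_{R_1+1}$. Moving a test function from $z$ to the minimizer $z'$ changes only the transport term, by at most $|v-v'||x-x'|/\eps$. This error tends to zero uniformly as $\eps\to0$, because $g$ is locally uniformly continuous. After adding $o(1)(t+R_0^2)$ to $g_\eps$, we therefore have $L^-g_\eps\ge0$ almost everywhere. Choose measurable $a,\mathbf b$ satisfying \eqref{e.bounds} such that $\cK g_\eps\ge0$ almost everywhere.

Mollify $g_\eps$, $a$, and $\mathbf b$, and call the results $g_j$ and $\cK_j$. By semiconcavity, the functions $\cK_jg_j$ are bounded below uniformly in $j$. They converge almost everywhere to $\cK g_\eps$. Hence their negative parts tend to zero in $L^{p_1}$ near $\overline{Q_{R_1}}$. On $Q_{R_1}$, bound these negative parts by smooth functions $k_j\ge0$, supported in $Q_{R_0}$, with $\|k_j\|_{L^{p_1}}\to0$.

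Let $u_j$ be the corresponding solutions from (a), so that $u_j\to0$ uniformly. Apply (b) to $g_j+u_j$. Letting $j\to\infty$ and then $\eps\to0$ completes the proof.
\end{proof}

\end{document}
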